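\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\WF}{WF}
\def\RR{\mathbb R}
\def\NN{\mathbb N}
\def\ZZ{\mathbb Z}
\def\ii{\mathrm i}
\def\la{\lambda}
\def\al{\alpha}
\def\be{\beta}
\def\ka{\kappa}
\def\pa{\partial}
\def\E{\mathcal E}
\def\R{\mathcal R}
\def\G{\mathcal G}
\def\Dd{\mathbf D}
\def\sD{\mathsf D}
\def\sG{\mathsf G}
\def\Mf{\mathfrak M}

\begin{document}
\title{On the logarithmic chains of resonances generated by cone points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the conjecture of Hillairet and Wunsch on the resonances of manifolds with conic singularities and Euclidean ends. For a generic nontrapping conic metric in dimension $n\ge2$, the resonances in every logarithmic neighborhood of $\RR_+$ form finitely many sequences $4\pi\mu t-\ii\mu\ln t+C+o(1)$, $t\in\NN$. The parameters $\mu$ are exactly the numbers $(m+\frac{n-1}2)/\ell$, where $m=0,1,2,\dots$ and $\ell$ is the length of a geodesic joining cone points. We find the number of sequences for each $\mu$ and deduce a Weyl law with a bounded remainder. For cones of product type, and in particular for nontrapping polygons without collinear vertices, the decomposition into sequences holds without the genericity condition. The method extends the distribution diagram of Albeverio and Karabash from point interactions to scatterers of infinite rank.
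\end{abstract}

{\small\noindent MSC-classes: 35B34, 35P20, 35P25, 58J47, 58J50
\tableofcontents}

\section{Introduction}

\subsection{Main goal and related studies}

Let $H$ be the Laplacian on a Riemannian manifold $X$ of dimension $n\ge2$ that is Euclidean outside a compact set. Its \emph{resonances} are the poles of the continuation of $(H-\la^2)^{-1}$ from the upper half-plane through the real line \cite{DZ19}. If $X$ is smooth and has no trapped geodesics, each logarithmic region $\{\re\la\ge1,\ \im\la\ge-M\ln|\la|\}$ contains only finitely many resonances \cite{V89}.

This is no longer so when $X$ has cone points, the basic example being the double of the exterior of a polygon. A wave that hits a cone point is diffracted in all directions \cite{CT82,MW04}. It can then travel between the cone points forever, losing a power of its frequency at each diffraction.

Burq \cite{B97} described the strings of resonances produced by one ray bouncing between an analytic corner and a wall in the plane. For general conic manifolds, Baskin and Wunsch \cite{BW13} proved that some logarithmic region is free of large resonances. Galkowski \cite{G17} showed that one can take any $M<\frac{n-1}{2\ell_{\max}}$, where $\ell_{\max}$ is the greatest length of a geodesic joining cone points. Under additional assumptions, the trace formula of \cite{FW17} gives at least $c_\varepsilon R^{1-\varepsilon}$ resonances of modulus at most $R$ for larger $M$ \cite{G17,HW20}.

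The most precise general result known to us is due to Hillairet and Wunsch \cite{HW20}. Under an assumption on the longest geodesics, they showed that the resonances near the first curve $\im\la=-\frac{n-1}{2\ell_{\max}}\ln\re\la$ obey a quantization condition, and that a gap follows this curve. Their theorem does not bound multiplicities and says nothing beyond the gap. They formulated the following problem \cite[Section 1]{HW20}.

\medskip\noindent
\textbf{Conjecture.} \emph{At least generically, all resonances in any logarithmic neighborhood of the real line lie on quantized curves $\im\la\sim-\mu_j\ln|\re\la|$.}
\medskip

The goal of this paper is to prove this conjecture, to find the numbers $\mu_j$, and to count the resonances on each curve.

We take the main idea from Albeverio and Karabash \cite{AK19}, who studied finitely many point interactions in $\RR^3$. There the resonances are the zeros of a finite determinant, which expands into terms $e^{\ii\la L}\la^{-\ka}$. Each passage between two centers costs a power of $\la$, so the convex hull of the points $(L,\ka)$, called the distribution diagram \cite{BC63}, has only positive slopes. The exponents $\ka$ lie in a lattice, so each segment of the diagram leads to a polynomial equation in one variable, and hence to equally spaced resonances.

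Such diagrams were later used for one-dimensional $\delta$-potentials in \cite{DMW24}. For logarithmic strings in potential scattering see \cite{C26}, and for related structures generated by homoclinic orbits see \cite{BFRZ18}.

\subsection{Overview of results and methods}

We call a sequence of the form
\begin{equation}\label{e:chain}
\la_t=4\pi\mu t-\ii\mu\ln t+C+o(1),\qquad t\in\NN,\quad t\to\infty,
\end{equation}
a \emph{chain with parameter $\mu$}. We work under the assumptions (A1)--(A3) of Section \ref{ss:geom}, which come from \cite{BW13,HW20}.

For cones of product type, Theorem \ref{t:prod} splits the resonances in any logarithmic region into finitely many chains, with multiplicities taken into account. For arbitrary conic metrics, Theorem \ref{t:main} gives the same decomposition under an explicit nondegeneracy condition (A4). It also shows that the parameters are exactly
\[
\mu=\frac{m+(n-1)/2}{\ell},\qquad m=0,1,2,\dots,
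\]
where $\ell$ runs through the lengths of the geodesics joining cone points. By Theorem \ref{t:gen}, condition (A4) is generic. These two theorems together prove the conjecture.

Unlike a point interaction, a cone point is not a scatterer of finite rank, and there is no finite determinant to start from. In Section \ref{s:det} we cut every geodesic joining cone points by a microlocal absorber and obtain a Fredholm determinant whose zeros are the resonances. This step is a variant of the monodromy reductions of \cite{SZ02,NSZ11}.

The error terms are controlled by the following observation. On Sobolev spaces whose norms \emph{do not depend on the frequency}, the resulting operator has finite rank up to any prescribed power of $\la$. A transversal mode of degree $m$ on a geodesic of length $\ell$ then acts like a passage between two point interactions, with the weight $e^{\ii\la\ell}\la^{-m-(n-1)/2}$. The distribution diagram is applied to the resulting expansion in Sections \ref{s:chains} and \ref{s:generic}.

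\medskip
\textbf{Notation.} We put $\NN_0=\NN\cup\{0\}$ and
\[
\Lambda_M=\{\la:\ \re\la\ge R_M,\ -M\ln|\la|\le\im\la\le1\},
\]
where $R_M$ is large and will be increased without mention. Unless stated otherwise, asymptotic statements refer to $\la\to\infty$ in $\Lambda_M$. A quantity is \emph{tempered} if it is $O(|\la|^C)$ for some $C$, and \emph{negligible} if it is $O(|\la|^{-C})$ for all $C$. The pairing $\langle\cdot,\cdot\rangle$ is bilinear, and $A^t$ is the corresponding transpose. Powers and logarithms are principal branches.

\section{Resonances of conic manifolds}\label{s:def}

\subsection{Cone points and edges}\label{ss:geom}

Let $X$ be a manifold of dimension $n\ge2$ with compact boundary, and let $g$ be a metric on its interior $X^\circ$. Outside a compact set, $X$ is isometric to a finite union of exteriors of Euclidean balls. Each connected component $Y$ of the boundary is called a \emph{cone point} and has a collar in which
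\[
g=dr^2+r^2h(r),\qquad 0\le r<20r_0 .
\]
Here $h(r)$ is a smooth family of metrics on $Y$ (see \cite[Theorem 1.2]{MW04} for this normal form). The manifold $(Y,h(0))$ is the \emph{link}. The metric is of \emph{product type} if $h(r)$ does not depend on $r$ in the collars.

Let $H\ge0$ be the Friedrichs Laplacian and $P(\la)=H-\la^2$. We denote by $\Sigma_M(H)$ the multiset of resonances with $\re\la\ge1$ and $\im\la\ge-M\ln|\la|$, the resolvent being continued through $\RR_+$. The resonances near $\RR_-$ are obtained by the reflection $\la\mapsto-\bar\la$.

The only geodesics that reach $Y$ are the \emph{radial} ones, $y=\mathrm{const}$. An \emph{edge} is an oriented geodesic of $X^\circ$ that starts and ends at cone points. Let $\E$ be the set of edges. An edge $e$ has a length $\ell_e$ and a reverse $\bar e$. It leaves its initial cone point $Y(e)$ in a direction $y_e\in Y(e)$, which we call a \emph{marked point}. Two points of a link are \emph{$\pi$-related} if they are joined by a geodesic of length $\pi$.

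Throughout the paper we assume the following.
\begin{itemize}
\item[(A1)] Every geodesic of $X^\circ$ that is defined for all positive times goes to infinity.
\item[(A2)] The set $\E$ is finite, and no two marked points of a link, distinct or equal, are $\pi$-related.
\item[(A3)] The ends of an edge are never conjugate. That is, no nonzero normal Jacobi field along an edge is a variation through radial geodesics at both ends.
\end{itemize}
Conditions (A1) and (A2) are the nontrapping and noncollinearity assumptions of \cite{HW20}. Condition (A3) is the nonconjugacy assumption of \cite{BW13}; it always holds for flat metrics.

We take $r_0$ so small that the edges meet the collars only along their radial ends. For each edge choose $r_e\in(r_0,2r_0)$, and let $x_e=(r_e,y_e)$. Conjugate points are discrete, so we can arrange that $x_e$ and $x_{\bar e}$ are not conjugate along $e$. Let $S_e$ be a small neighborhood of $x_e$ in $\{r=r_e\}$, with coordinates $y\in\RR^{n-1}$ centered at $y_e$. Let $q_e$ be the outward radial unit covector at $x_e$. The edge $e$ passes first through $q_e$ and then through $-q_{\bar e}$.

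Let $d_e(y',y)$ be the length of the geodesic close to $e$ that joins $y\in S_e$ to $y'\in S_{\bar e}$. Put
\[
\Phi_e(y',y)=r_e+d_e(y',y)+r_{\bar e}.
\]
The origin is a critical point of $\Phi_e$ with the critical value $\ell_e$. The Hessian $Q_e$ at this point is invertible by (A3), and we shrink the sets $S_e$ so that there are no other critical points. The mixed block $\pa_{y'}\pa_y\Phi_e$ of $Q_e$ is also invertible, because $x_e$ and $x_{\bar e}$ are not conjugate.

\subsection{Waves with complex frequencies}\label{ss:waves}

We call an operator on functions of $(t,x)$ \emph{stationary} if its kernel has the form $A(t-t',x,x')$ with compact support in the first variable. It maps $e^{-\ii\la t}u$ to $e^{-\ii\la t}A(\la)u$, where
\[
A(\la)=\int e^{\ii\la t}A(t,\cdot,\cdot)\,dt
\]
is entire in $\la$. All pseudodifferential and Fourier integral operators below are classical and stationary, and their kernels are compactly supported away from the cone points. The time frequency does not vanish on their microsupports. Hence $A(\la)$ has a smooth kernel, which is tempered in every $C^k$-norm.

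\begin{lem}\label{l:Lap}
Let $k$ be a compactly supported distribution on $\RR$ such that $\hat k(\xi)=\int e^{\ii\xi t}k(t)\,dt$ is a symbol of order $m$ as $\xi\to+\infty$. Then $\hat k(\la)=O(|\la|^m)$ in $\Lambda_M$. If $\hat k(\xi)$ has a full expansion in decreasing powers of $\xi$, then $\hat k(\la)$ has the same expansion in powers of $\la$.
\end{lem}

\begin{proof}
Expand $e^{-t\im\la}$ by Taylor's formula up to order $J$. The remainder is $t^J$ times a function whose derivatives are $O(|\la|^C)$ near the support of $k$, with an exponent $C$ independent of $J$ and of the order of the derivative. The transform of $t^Jk$ is $O(\xi^{m-J})$ as $\xi\to+\infty$. Hence
\[
\hat k(\la)=\sum_{j<J}\frac{(\ii\im\la)^j}{j!}\,\hat k^{(j)}(\re\la)+O(|\la|^{C+m-J}).
\]
Both claims follow by taking $J$ large.
\end{proof}

We shall argue with sequences $\la_j\in\Lambda_M$ such that $\re\la_{j+1}\ge2\re\la_j$, and with sequences $u=(u_j)$ that are tempered in $L^2_{\mathrm{loc}}$. Let $\WF(u)\subset T^*X^\circ$ be the semiclassical wavefront set with the small parameter $1/\re\la_j$. We say that $u$ is \emph{regular} at $q$ if $q\notin\WF(u)$. We write $u\equiv v$ at $q$ if $u-v$ is regular at $q$.

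The series $w=\sum_je^{-\ii\la_jt}u_j$ converges to a distribution. The term $u_j$ is recovered from $w$, up to a negligible error, by integration against $e^{\ii\la_jt}\phi(t)$, where $\phi\in C_c^\infty(\RR)$ and $\int\phi=1$. So, by a standard argument, $(x,\xi)\in\WF(u)$ if and only if $(t,x;-1,\xi)\in\WF(w)$, for any $t$. We identify these covectors. In this way results on the wave equation apply to sequences.

We use the following known facts.
\begin{itemize}
\item[(F1)] Outside $\WF(Pu)$, the set $\WF(u)$ consists of unit covectors and is invariant under the geodesic flow \cite[Section 26.1]{H}.

\item[(F2)] A singularity of a wave that reaches a cone point leaves it at once along radial geodesics. At times when no singularity arrives, the wave is smooth near the cone point, in the sense of the domains of the powers of $H$ \cite{MW04,MVW08}. In particular, let $Pu$ be negligible near $Y$, and let $u$ be regular at all inward radial unit covectors near $Y$. Then $u$ is negligible near $Y$.

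\item[(F3)] We call $u$ \emph{outgoing} if on each end it is the free outgoing resolvent applied to a compactly supported function. Let $u$ be outgoing, let $Pu$ be supported in a fixed compact set, and let $u$ be tempered on a larger one. The formula for the free resolvent shows that $u$ is tempered on all compact sets and is regular at all distant inward covectors.

\item[(F4)] Let $\Dd_Y(y,y')$ be the kernel of $\exp\bigl(-\ii\pi\sqrt{\Delta_Y+(n-2)^2/4}\,\bigr)$, where $\Delta_Y\ge0$ is the Laplacian of the link. It is smooth where $y$ and $y'$ are not $\pi$-related. For such $y,y'$ and small $r,r'$, the kernel of $e^{-\ii t\sqrt H}$ near $t=r+r'$ is
\[
\int_0^\infty e^{\ii(r+r'-t)\xi}a(x,x',\xi)\,d\xi
\]
up to a smooth function. Here $a$ is a symbol of order $0$. Modulo symbols of order $-\frac12+\varepsilon$ it equals $b(x)\Dd_Y(y,y')b(x')$, with a smooth nonvanishing $b$. For metrics of product type, $a$ has a full expansion in powers of $\xi^{-1/2}$. See \cite{CT82,FW17} and the statement in \cite[Section 2]{HW20}.

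\item[(F5)] Non-radial geodesics leave a collar in both time directions. If a sequence of them comes arbitrarily close to $Y$, then the limits of their entry and exit directions are $\pi$-related \cite[Section 1]{MW04}.
\end{itemize}

\section{The characteristic determinant}\label{s:det}

\subsection{Cutting the edges}

\begin{lem}\label{l:geo}
There are neighborhoods $O_e$ of $q_e$, in the set of unit covectors over $S_e$, with the following property. A geodesic that passes through a non-radial covector of $O_e$ comes from infinity and meets none of the sets $\pm O_{e'}$ before this passage.
\end{lem}

\begin{proof}
Suppose the claim fails for neighborhoods shrinking to the points $q_e$. Then it fails along a sequence of non-radial covectors that converges to some $q_e$. Followed backwards, the corresponding geodesics come arbitrarily close to $Y(e)$ and then leave the collar. By (F5), a subsequence converges after this passage to a radial geodesic whose direction is $\pi$-related to $y_e$.

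By (A2), this direction is not marked. So the limit geodesic is not an edge, and it contains none of the covectors $\pm q_{e'}$. By (A1), it goes to infinity. Continuity of the flow gives the claim for all late members of the subsequence, a contradiction.
\end{proof}

Reversing time, we see that a geodesic through a non-radial covector of $-O_e$ goes to infinity. We shrink the sets $O_e$ so that each edge $e$ meets the sets $\pm O_{e'}$ only at $q_e$ and $-q_{\bar e}$.

Let $\Psi_e$ be a pseudodifferential operator that is microlocally the identity near $q_e$. We take its microsupport close to $q_e$, and such that the unit covectors over $S_e$ in it belong to $O_e$. Let $\R_e$ be $\Psi_e$ followed by the restriction to $S_e$. Thus $\R_e$ records the waves that leave $Y(e)$ along $e$. Its transpose $\R_e^t$ turns a function on $S_e$ into a simple layer that radiates towards $Y(e)$.

Next we define an operator $\G_e$ from $S_e$ to $S_{\bar e}$. Both hypersurfaces are transversal to $e$. So the solutions of the wave equation that are microlocalized near $e$ are parametrized by their traces on either of them. The map $\mathcal T_e$ from the first trace to the second is an elliptic Fourier integral operator of order $0$.

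A simple layer with the density $f$ on $S_{\bar e}$ emits a solution along the part of $e$ beyond $x_{\bar e}$. The trace of this solution is $\mathcal V_ef$, where $\mathcal V_e$ is an elliptic pseudodifferential operator of order $-1$. We put $\G_e=\mathcal V_e^{-1}\mathcal T_e$ microlocally near the edge. We multiply its kernel by a cut-off function of $(y',y)$ that equals $1$ near the origin and has small support.

Since $x_e$ and $x_{\bar e}$ are not conjugate, this kernel is conormal to $\{t=d_e(y',y)\}$. By Lemma \ref{l:Lap},
\begin{equation}\label{e:G}
\G_e(\la)(y',y)=\la^{\frac{n+1}2}e^{\ii\la d_e(y',y)}g_e(y',y;\la),
\qquad g_e\sim\sum_{j\ge0}g_{e,j}\la^{-j},
\end{equation}
in $C^\infty$, where $g_{e,0}(0,0)\ne0$.

Let $S$ be the disjoint union of the sets $S_e$. Let $\R$ and $\G$ be the operators with the components $\R_e$ and $\G_e$, and put
\[
B(\la)=\R^t\G\R=\sum_{e\in\E}\R_{\bar e}^t\,\G_e\,\R_e .
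\]
If $Pu$ is regular on the microsupports of all $\Psi_e$, the construction gives two properties.
\begin{itemize}
\item[(B1)] Every unit covector in $\WF(Bu)$ belongs to some $-O_{\bar e}$, and the geodesic through it has crossed $O_e$ earlier at a point of $\WF(u)$.
\item[(B2)] Let $Pu$ be regular on $e$ before $x_{\bar e}$. Let $v\equiv u$ on a segment of $e$ just before $x_{\bar e}$, and let $Pv\equiv-Bu$ from there on. Then $v$ is regular on $e$ beyond $x_{\bar e}$.
\end{itemize}
Property (B2) holds because the layer $Bu$ emits exactly the continuation of the arriving wave $u$, so that the two waves cancel.

Fix a compact set $X_0\subset X$ that contains the non-Euclidean part of $X$ and the supports of the operators above. Let $X_1$ be a larger compact set.

\begin{prop}\label{p:det}
For $\la\in\Lambda_M$ and $f\in L^2(X_0)$, the equation $(P+B)u=f$ has a unique outgoing solution $u=\widetilde R(\la)f$. The operator $\widetilde R(\la):L^2(X_0)\to L^2(X_1)$ is holomorphic and tempered. The resonances in $\Lambda_M$ coincide, with multiplicities, with the zeros of
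\[
F(\la)=\det\bigl(1-\R\widetilde R\,\R^t\G\bigr).
\]
\end{prop}

\begin{proof}
We first show that, for some $C$,
\begin{equation}\label{e:apriori}
\|u\|_{L^2(X_1)}\le|\la|^C\,\|(P+B)u\|_{L^2}
\end{equation}
whenever $u$ is outgoing and $(P+B)u$ is supported in $X_0$. If this fails, there is a sequence $u$ as in Section \ref{ss:waves} such that $\|u_j\|_{L^2(X_1)}=1$ and $(P+B)u$ is negligible.

Consider a geodesic that comes from infinity. By (F3), $u$ is regular on its distant part. By (F1), regularity propagates forward until the geodesic meets one of the sets $-O_{\bar e}$. By (B1), $Bu$ is regular at that point as well. Hence $u$ is regular on the whole geodesic.

By (B2) with $v=u$, the sequence $u$ is regular on the final part of each edge. By (A1), a radial geodesic that arrives at a cone point either is an edge or comes from infinity. So (F2) shows that $u$ is negligible near all cone points.

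Now the propagation argument applies also to the geodesics that start at cone points. Thus $\WF(u)$ contains no unit covectors. It follows that $Bu$ is negligible. By ellipticity, $u$ is then negligible on $X_1$. This contradiction proves (\ref{e:apriori}).

Let $P_\theta(\la)$ be the operator obtained from $P(\la)$ by complex scaling outside $X_1$; see \cite{SZ91} and \cite[Section 4.5]{DZ19}. It is Fredholm of index $0$. The points where it is not invertible are the resonances, and the multiplicities agree. Solutions of the scaled equation with a right-hand side in $L^2(X_0)$ coincide on $X_1$ with outgoing solutions.

The operator $B$ is of trace class and acts inside $X_0$. So $P_\theta+B$ has index $0$, and it is injective by (\ref{e:apriori}). This gives $\widetilde R$ with the stated properties. Finally,
\[
P_\theta=\bigl(1-B(P_\theta+B)^{-1}\bigr)(P_\theta+B).
\]
The second factor is invertible, and the determinant of the first equals $F$. The last claim follows from the Gohberg--Sigal theory \cite[Appendix C]{DZ19}.
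\end{proof}

\begin{prop}\label{p:D}
The kernel $D_{ee'}(y,y';\la)$ of the operator
\[
\la e^{-\ii\la(r_e+r_{e'})}\,\R_e\widetilde R\,\R_{e'}^t
\]
is bounded in $C^\infty$. It is negligible if $Y(e)\ne Y(e')$. If $Y(e)=Y(e')=Y$, then near the origin
\begin{equation}\label{e:D}
D_{ee'}(y,y';\la)=b_e(y)\,\Dd_Y(y,y')\,b_{e'}(y')+o(1)\quad\text{in }C^\infty,
\end{equation}
with smooth nonvanishing $b_e$. For metrics of product type, $D_{ee'}$ has a full expansion in powers of $\la^{-1/2}$.
\end{prop}

\begin{proof}
Let $\psi$ be smooth, equal to $1$ for $t\le10r_0$ and to $0$ for $t\ge11r_0$. Put
\[
E(\la)=\int_0^\infty e^{\ii\la t}\psi(t)\,\frac{\sin t\sqrt H}{\sqrt H}\,dt .
\]
We claim that $\R(\widetilde R-E)\R^t$ is negligible. It suffices to test this on bounded sequences $f$ in $L^2(S)$. Put
\[
u=\widetilde R\,\R^tf,\qquad u_1=E\,\R^tf,\qquad v=u-u_1 .
\]
By (F1) and (F2), the unit covectors in $\WF(u_1)$ are reached from the sets $-O_e$ in time at most $11r_0$, possibly after a diffraction. These rays are almost radial, and they have left $\{r<4r_0\}$ by the time $10r_0$. Therefore $Pu_1-\R^tf$ is negligible in $\{r<4r_0\}$, and so
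\[
Pv=-Bu\quad\text{in }\{r<4r_0\}
\]
up to a negligible term. Also, $u_1$ is regular at the inward radial covectors with $r>2r_0$.

Let $q\in O_e$ be non-radial. By Lemma \ref{l:geo}, its geodesic comes from infinity and meets no set $-O_{e'}$ before $q$. Hence both $u$ and $u_1$ are regular at $q$.

To treat the radial covectors of $O_e$, let $\gamma$ be a radial geodesic that arrives at a cone point $Y$. At the point of $\gamma$ with $r=3r_0$ we have $v\equiv u$. There are two cases.
\begin{itemize}
\item If $\gamma$ is an edge, then $v$ is regular on its final part by (B2).
\item Otherwise $\gamma$ comes from infinity. It meets no set $-O_{e'}$ before its last entry into the collar of $Y$, since it would then go to infinity. So $u$ is regular on $\gamma$ up to the point with $r=3r_0$. By (B1), $Bu$ is regular on $\gamma$. Hence $v$ is regular on the rest of $\gamma$.
\end{itemize}
By (F2), $v$ is negligible near $Y$. By (F1), it is regular at the outward radial covectors with $r<3r_0$. Thus $v$ is regular on all the sets $O_e$, and $\R v$ is negligible.

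This proves the claim in the operator norm on $L^2(S)$. The kernels are tempered in every $C^k$-norm, so by interpolation the claim holds in $C^\infty$.

It remains to describe $\R_eE\,\R^t_{e'}$. By Lemma \ref{l:geo}, no geodesic of $X^\circ$ leads from $-O_{e'}$ to $O_e$. So the corresponding time-dependent kernel is singular only if $Y(e)=Y(e')$, and then only on the diffracted front $t=r_e+r_{e'}$.

By (A2), fact (F4) applies on this front. Passing from $e^{-\ii t\sqrt H}$ to $\sin(t\sqrt H)/\sqrt H$ multiplies the leading amplitude by $\ii/(2\xi)$. The operators $\Psi_e$ preserve conormality and act as the identity near the marked points. Lemma \ref{l:Lap} completes the proof.
\end{proof}

\subsection{Expansion into exponential monomials}

Let $G_e$ be the operator with the kernel $\la^{(n-1)/2}e^{\ii\la\Phi_e}g_e$. Let $G$ and $D$ be the operators on $S$ with the components $G_e$ and $D_{ee'}$. By (\ref{e:G}), conjugation with the constants $e^{\ii\la r_e}$ gives
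\[
F=\det(1-DG).
\]

A \emph{mode} is a pair $(e,\al)\in\E\times\NN_0^{n-1}$. We introduce two matrices indexed by modes,
\[
\sD_{(e,\al),(e',\be)}=\frac{\pa_y^\al\pa_{y'}^\be D_{ee'}(0,0;\la)}{\al!\,\be!},
\qquad
\sG_{(\bar e,\be),(e,\al)}=\langle G_ey^\al,y'^\be\rangle ,
\]
all other entries of $\sG$ being zero. By Proposition \ref{p:D}, each entry of $\sD$ has a limit. We denote the limit matrix by $\sD^0$.

The method of stationary phase in $2(n-1)$ variables \cite[Theorem 7.7.5]{H} and Lemma \ref{l:Lap} give
\begin{gather}
\sG_{(\bar e,\be),(e,\al)}=e^{\ii\la\ell_e}\la^{-(n-1+|\al|+|\be|)/2}\bigl(\sG^0_{(\bar e,\be),(e,\al)}+o(1)\bigr),\label{e:sG}\\
\sG^0_{(\bar e,\be),(e,\al)}=c_e\exp\bigl(\tfrac\ii2\langle Q_e^{-1}\pa,\pa\rangle\bigr)(y'^\be y^\al)\big|_{y'=y=0},\qquad c_e\ne0.\label{e:sG0}
\end{gather}
The last factor in (\ref{e:sG}) has a full expansion in powers of $\la^{-1/2}$.

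For a finite set $I$ of modes, put
\[
L(I)=\sum_{(e,\al)\in I}\ell_e,\qquad
\ka(I)=\sum_{(e,\al)\in I}\Bigl(|\al|+\frac{n-1}2\Bigr).
\]
A pair $(I,J)$ is \emph{balanced} if, for each $e$, the set $J$ has as many modes on $\bar e$ as $I$ has on $e$. For such a pair, $L(I)=L(J)$ and $\ka(I)+\ka(J)\in\ZZ$.

\begin{prop}\label{p:exp}
For every $M$ and all sufficiently large $N$,
\begin{equation}\label{e:exp}
F(\la)=\sum_{(I,J)}c_{I,J}(\la)\,e^{\ii\la L(I)}\la^{-(\ka(I)+\ka(J))/2}+O(|\la|^{-1})
\end{equation}
in $\Lambda_M$. The sum is taken over the balanced pairs of sets of modes with $|\al|<N$, and
\[
c_{\varnothing,\varnothing}=1,\qquad
c_{I,J}(\la)=(-1)^{|I|}\det\sD^0_{I,J}\det\sG^0_{J,I}+o(1).
\]
For metrics of product type, each $c_{I,J}$ has a full expansion in powers of $\la^{-1/2}$.
\end{prop}

\begin{proof}
Put $C_0=M\max\ell_e$. Let $f$ and $f'$ be functions on $S_e$ and $S_{\bar e}$ whose orders of vanishing at the origin add up to at least $j$. Then, for all sufficiently large $K$ (depending on $j$ and $M$),
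\begin{equation}\label{e:sp}
|\langle G_ef,f'\rangle|\le C|\la|^{C_0-j/2}\,\|f\|_{H^K}\|f'\|_{H^K}.
\end{equation}
The Sobolev norms here are the ordinary ones and do not depend on $\la$.

To prove (\ref{e:sp}), factor out $e^{\ii\la\ell_e}$ and apply \cite[Theorem 7.7.5]{H} with the large parameter $\re\la$. Include $e^{-\im\la\,(\Phi_e-\ell_e)}$ in the amplitude. The terms of the expansion with index less than $j/2$ vanish. In the other terms the extra factor contributes only powers of $\ln|\la|$, which are absorbed by the spare factor $|\la|^{-(n-1)/2}$. In the remainder it contributes a fixed power of $|\la|$, which is absorbed by taking enough terms.

Let $\Pi_N$ replace a function on each $S_e$ by its Taylor polynomial of degree less than $N$, multiplied by a fixed cut-off that equals $1$ on the relevant supports. Put $T_N=D\,\Pi_N^tG\,\Pi_N$. We have
\[
(DGf)(y)=\langle Gf,D(y,\cdot)\rangle,
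\]
and the kernel of $D$ is bounded in $C^\infty$. By (\ref{e:sp}), $DG-T_N$ maps $H^K$ to $H^{K+n}$ with norm $O(|\la|^{C_0-N/2})$ when $K$ is large. Therefore its trace norm on $H^K$ satisfies
\begin{equation}\label{e:tr}
\|DG-T_N\|_{\mathrm{tr}}\le C|\la|^{C_0-N/2}.
\end{equation}
All these operators are smoothing, so their determinants do not depend on $K$.

Fix $N_0>2C_0$, and let $\rho$ be the number of modes with $|\al|<N_0$. The operator $T_{N_0}$ has rank at most $\rho$ and norm $O(|\la|^{C_0})$. By (\ref{e:tr}) with $N=N_0$ and Weyl's inequalities,
\[
|\det(1-DG-A)|\le C|\la|^{\rho C_0}\qquad\text{whenever }\|A\|_{\mathrm{tr}}\le1 .
\]
The exponent $\rho C_0$ does not depend on $N$ or $K$. Take $A=z(T_N-DG)$ and apply Cauchy's inequality in $z$. This gives
\[
F-\det(1-T_N)=O\bigl(|\la|^{(\rho+1)C_0-N/2}\bigr),
\]
which is $O(|\la|^{-1})$ for large $N$.

Finally, $\det(1-T_N)=\det(1-\sD\sG)$, where both matrices are restricted to the modes with $|\al|<N$. By the Cauchy--Binet formula,
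\[
\det(1-\sD\sG)=\sum_{|I|=|J|}(-1)^{|I|}\det\sD_{I,J}\det\sG_{J,I}.
\]
The minor $\det\sG_{J,I}$ vanishes unless $(I,J)$ is balanced. Taking the factors in (\ref{e:sG}) out of its rows and columns, we obtain (\ref{e:exp}).
\end{proof}

\section{Logarithmic asymptotic chains of resonances}\label{s:chains}

\subsection{The distribution diagram and logarithmic strips}

Let $\mathcal P$ be a finite set that consists of $(0,0)$ and of points $(L,\ka)$ with $L>0$ and $2\ka\in\NN$. The \emph{distribution diagram} of $\mathcal P$ is the lower boundary of its convex hull. It is a polygonal line that starts at the origin and has increasing positive slopes.

The next lemma is the argument of \cite[Chapter 12]{BC63} and \cite[Section 3]{AK19} in the form that we need.

\begin{lem}\label{l:zeros}
Let $F$ be holomorphic in $\Lambda_M$, and let
\begin{equation}\label{e:form}
F(\la)=\sum_{(L,\ka)\in\mathcal P}\bigl(a_{L,\ka}+o(1)\bigr)e^{\ii\la L}\la^{-\ka}.
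\end{equation}
Assume that $M$ is not a slope of the diagram. Assume also that $a_{L,\ka}\ne0$ at the origin and at the ends of all segments with slopes less than $M$.

Then the zeros of $F$ in $\Lambda_M$ form, with multiplicities and up to a finite set, a finite union of chains. A segment from $(L^-,\ka^-)$ to $(L^+,\ka^+)$ with the slope $\mu<M$ contributes exactly $2(\ka^+-\ka^-)$ chains with parameter $\mu$.
\end{lem}

\begin{proof}
Put $\nu=-\im\la/\ln|\la|$. Then $|e^{\ii\la L}\la^{-\ka}|=|\la|^{\nu L-\ka}$. If $\nu$ is not a slope, the function $\nu L-\ka$ has a unique maximum on $\mathcal P$, attained at a vertex of the diagram. The term of this vertex dominates the sum of all others as soon as $|\nu-\mu|\ln|\la|\ge C$ for every slope $\mu$, where $C$ is a large constant. So all large zeros lie in the strips
\[
\bigl|\im\la+\mu\ln|\la|\bigr|\le C,\qquad\mu<M.
\]

In such a strip, use the conformal variable $\zeta=(\la+\ii\mu\ln\la)/(2\mu)$. It ranges over a horizontal half-strip, and $e^{\ii\zeta}=e^{\ii\la/(2\mu)}\la^{-1/2}$. The points of $\mathcal P$ on the segment have the form $(L^-+\frac j{2\mu},\ka^-+\frac j2)$ with integer $j$. All other points give smaller terms. Hence
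\[
e^{-\ii\la L^-}\la^{\ka^-}F(\la)=p(e^{\ii\zeta})+o(1),
\]
where $p$ is a polynomial of degree $2(\ka^+-\ka^-)$ and $p(0)\ne0$.

Enlarge $C$ so that all zeros of $p(e^{\ii\zeta})$ lie inside the corresponding horizontal strip. By Rouch\'e's theorem, the large zeros of $F$ in the strip are
\[
\zeta=2\pi t-\ii\ln\omega+o(1),\qquad t\in\NN,
\]
where $\omega$ runs through the roots of $p$ with their multiplicities. Solving for $\la$, we get (\ref{e:chain}) with the constant $-\ii\mu\ln(4\pi\mu)-2\ii\mu\ln\omega$.
\end{proof}

\subsection{Cones of product type}

\begin{thm}\label{t:prod}
Let $g$ be of product type and satisfy (A1)--(A3). Then there are a set $\Mf\subset\RR_+$, possibly empty and without finite accumulation points, and numbers $\rho(\mu)\in\NN$, $\mu\in\Mf$, with the following property.

For every positive $M\notin\Mf$, the multiset $\Sigma_M(H)$ is, up to finitely many elements, the union of $\rho(\mu)$ chains with parameter $\mu$ for each $\mu\in\Mf\cap(0,M)$.
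\end{thm}

\begin{proof}
Fix $M'$, and collect the terms of (\ref{e:exp}) in $\Lambda_{M'}$ that have the same value $L(I)=L$. The coefficient of $e^{\ii\la L}$ has a full expansion in powers of $\la^{-1/2}$. If this expansion vanishes, the term is negligible. Otherwise the coefficient equals $(a+o(1))\la^{-\ka}$ with $a\ne0$, where $2\ka\in\NN$ for $L>0$.

We absorb all errors in the term with $L=0$. This gives (\ref{e:form}) with all $a_{L,\ka}\ne0$. By Proposition \ref{p:det} and Lemma \ref{l:zeros}, the required decomposition holds for every $M<M'$ that is not a slope.

The slopes below $M'$ and the numbers of their chains are determined by the resonances themselves. So they do not change when $M'$ increases.
\end{proof}

\begin{cor}
Let $\Omega\subset\RR^2$ be the exterior of finitely many disjoint polygons, and let its double satisfy (A1) and (A2). Then, in every logarithmic region, all but finitely many Dirichlet and Neumann resonances of $\Omega$ with $\re\la\ge1$ belong to a finite union of chains.
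\end{cor}

\begin{proof}
The double is flat, so it is of product type and satisfies (A3). Its resonances are the union of the Dirichlet and the Neumann resonances of $\Omega$.
\end{proof}

\section{Geometry of the edges and parameters of the chains}\label{s:generic}

\subsection{The generic case}

We now allow arbitrary conic metrics. For $\mu>0$, let
\[
I(\mu)=\Bigl\{(e,\al):\ |\al|+\frac{n-1}2<\mu\ell_e\Bigr\}.
\]
This finite set jumps exactly at the points of
\[
\Mf_0=\Bigl\{\frac{m+(n-1)/2}{\ell_e}:\ m\in\NN_0,\ e\in\E\Bigr\}.
\]
For a cone point $Y$, put
\[
W_Y(\mu)=\det\bigl[\pa_y^\al\pa_{y'}^\be\Dd_Y(y_e,y_{e'})\bigr].
\]
Here the rows $(e,\al)$ and the columns $(e',\be)$ run through the modes of $I(\mu)$ whose edges start at $Y$. An empty determinant equals $1$. Our nondegeneracy condition is the following.
\begin{itemize}
\item[(A4)] $W_Y(\mu)\ne0$ for all cone points $Y$ and all $\mu>0$.
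\end{itemize}
This is a countable family of conditions. They involve only the links, the marked points, and the lengths of the edges, and they do not depend on the choice of coordinates.

\begin{thm}\label{t:main}
Let $g$ satisfy (A1)--(A4), and let $M\in\RR_+\setminus\Mf_0$. Then:

\noindent(i) Up to finitely many elements, the multiset $\Sigma_M(H)$ is a finite union of chains.

\noindent(ii) The parameters of these chains are exactly the points of $\Mf_0\cap(0,M)$. The number of chains with parameter $\mu$ is
\[
\rho(\mu)=\sum(2m+n-1)\binom{m+n-2}{n-2},
\]
where the sum is over all $(e,m)\in\E\times\NN_0$ such that $m+\frac{n-1}2=\mu\ell_e$.

\noindent(iii) With $m_e=\lfloor M\ell_e-\frac{n-1}2\rfloor$, we have, as $R\to\infty$,
\[
\#\{\la\in\Sigma_M(H):\re\la\le R\}=\frac R{2\pi}\sum_{e:\ m_e\ge0}\ell_e\binom{m_e+n-1}{n-1}+O(1).
\]
\end{thm}

To show that (A4) is generic, it is enough to vary the opening of the cones. Let $\chi(r)$ be a cut-off that equals $1$ near $0$ and vanishes for $r\ge r_0$. For $s$ close to $1$, let $g_s$ be equal to $g$ outside the collars and to
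\[
dr^2+r^2\bigl(1+(s^{-2}-1)\chi(r)\bigr)h(r)
\]
inside them.

\begin{thm}\label{t:gen}
Let $g$ satisfy (A1)--(A3). Then there is an open interval $\mathcal I\ni1$ such that, for $s\in\mathcal I$, the metric $g_s$ satisfies (A1)--(A3) and has the same edges as $g$. The set of $s\in\mathcal I$ for which $g_s$ violates (A4) is a countable union of relatively closed sets of measure zero.
\end{thm}

\subsection{Proofs of Theorems \ref{t:main} and \ref{t:gen}}

\begin{lem}\label{l:Wick}
For every edge $e$ and every $m\in\NN_0$, the matrix (\ref{e:sG0}) with $|\al|,|\be|\le m$ is invertible.
\end{lem}

\begin{proof}
Let $\Xi$ be the off-diagonal block of $Q_e^{-1}$. By Jacobi's identity for complementary minors,
\[
\det\Xi=\pm\det(\pa_{y'}\pa_y\Phi_e)/\det Q_e\ne0 .
\]
The exponential in (\ref{e:sG0}) is a product of three commuting factors. Two of them differentiate only in $y$ or only in $y'$. They act on polynomials of degree at most $m$ as invertible triangular maps.

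The third factor is $\exp(\ii\langle\pa_{y'},\Xi\,\pa_y\rangle)$. After evaluation at the origin it pairs only homogeneous polynomials of equal degrees. This pairing is nondegenerate in each degree, because $\Xi$ is invertible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Use (\ref{e:exp}) with $N>(M+1)\max\ell_e$. It has the form (\ref{e:form}), where $\mathcal P$ is the set of the points
\[
(L,\ka)=\bigl(L(I),\tfrac12(\ka(I)+\ka(J))\bigr)
\]
over all balanced pairs. Since $L(I)=L(J)$,
\[
\mu L-\ka=\frac12\sum_{(e,\al)\in I}\Bigl(\mu\ell_e-|\al|-\frac{n-1}2\Bigr)
+\frac12\sum_{(e,\al)\in J}\Bigl(\mu\ell_e-|\al|-\frac{n-1}2\Bigr).
\]
Let $\mu\le M+1$ and $\mu\notin\Mf_0$. Among all pairs of sets of modes, the right-hand side is maximal only for $I=J=I(\mu)$. This pair is balanced, because $\ell_{\bar e}=\ell_e$.

Therefore the relevant vertices of the diagram are the points $(L(I(\mu)),\ka(I(\mu)))$. Its slopes below $M+1$ are the points of $\Mf_0$ below $M+1$. Each of these vertices comes from one term of (\ref{e:exp}), whose limit coefficient is
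\[
\pm\det\sD^0_{I(\mu),I(\mu)}\,\det\sG^0_{I(\mu),I(\mu)} .
\]

The second determinant is a product over the edges and does not vanish by Lemma \ref{l:Wick}. By Proposition \ref{p:D}, the first determinant is a product over the cone points. Multiplication by the functions $b_e$ in (\ref{e:D}) is an invertible triangular map on jets of each order. So the factor that corresponds to $Y$ is a nonzero multiple of $W_Y(\mu)$, and it does not vanish by (A4).

Proposition \ref{p:det} and Lemma \ref{l:zeros} now give (i). The number $\rho(\mu)$ is twice the jump of $\ka(I(\cdot))$ at $\mu$. There are $\binom{m+n-2}{n-2}$ multi-indices of degree $m$, and (ii) follows.

A chain with parameter $\mu$ has $R/(4\pi\mu)+O(1)$ members with $\re\la\le R$. On the segment with the slope $\mu$ we have $\ka^+-\ka^-=\mu(L^+-L^-)$. Summing over the segments, we get the total $R\,L(I(M))/(2\pi)+O(1)$. This is (iii).
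\end{proof}

\begin{proof}[Proof of Theorem \ref{t:gen}]
\emph{Stability of (A1)--(A3).} Radial segments are geodesics of $g_s$, and the functions $\Phi_e$ do not depend on $s$. So the edges of $g$ are edges of $g_s$ with the same lengths. They satisfy (A3), and there are no other edges close to them. The marked points are not $\pi$-related for $s$ near $1$, since this is an open condition.

The proof of (F5) concerns an ordinary differential equation and is uniform in $s$. Hence limits of $g_s$-geodesics as $s\to1$ are concatenations of $g$-geodesics that pass through cone points only between $\pi$-related directions. By (A2), such a concatenation contains at most one edge. By (A1), it cannot stay in a compact set for an infinite time.

Consequently, $g_s$-geodesic segments in a fixed compact set have uniformly bounded lengths for $s$ near $1$. This gives (A1). It also shows that additional edges of $g_s$ would converge to a single edge of $g$, which is impossible. So (A2) and (A3) hold on some interval $\mathcal I\ni1$.

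\emph{Analytic continuation of the determinants.} Fix $Y$ and $\mu$ such that $W_Y(\mu)$ is not the empty determinant. The link of $g_s$ has the Laplacian $s^2\Delta_Y$. Let $\phi_j$ be a real orthonormal basis of eigenfunctions of $\Delta_Y$, with the eigenvalues $\sigma_j^2$, where $0=\sigma_0<\sigma_1\le\dots$.

Let $v_j\in\RR^k$ be the vector of the derivatives $\pa^\al\phi_j(y_e)$ indexed by the rows of $W_Y(\mu)$. These derivatives are linearly independent functionals on $C^\infty(Y)$, so the vectors $v_j$ span $\RR^k$. Put $c=(n-2)^2/4$. Up to a nonzero factor, the determinant $W_Y(\mu)$ for $g_s$ is
\[
W(s)=\det\sum_j\exp\Bigl(-\ii\pi\sqrt{s^2\sigma_j^2+c}\Bigr)v_jv_j^t ,
\]
where the series is understood as a distribution in $s\in\mathcal I$.

The series converges and is holomorphic in the quadrant $\{\re s>0>\im s\}$. Near $\mathcal I$ it is bounded by a power of $1/|\im s|$. Its boundary value on $\mathcal I$ is smooth. Indeed,
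\[
\exp\bigl(-\ii\pi\sqrt{s^2\Delta_Y+c}\,\bigr)
\]
is the product of $e^{-\ii\pi s\sqrt{\Delta_Y}}$ and a pseudodifferential operator that depends smoothly on $s$, and no geodesic of length $\pi s$ joins marked points. A holomorphic function with a smooth distributional boundary value is continuous up to the boundary. So $W$ is holomorphic in the quadrant and continuous up to $\mathcal I$.

\emph{The function $W$ is not identically zero.} By the Cauchy--Binet formula, in the quadrant
\[
W(s)=\sum_{|\mathcal J|=k}\bigl(\det[v_j]_{j\in\mathcal J}\bigr)^2
\prod_{j\in\mathcal J}\exp\Bigl(-\ii\pi\sqrt{s^2\sigma_j^2+c}\Bigr).
\]
Let $\sigma_*$ be the minimum of $\sum_{j\in\mathcal J}\sigma_j$ over those $\mathcal J$ for which $(v_j)_{j\in\mathcal J}$ is a basis. Every minimizing set contains the index $0$. Otherwise the nonzero vector $v_0$ could replace one of the basis vectors and lower the sum.

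Let $s\to\infty$ along the ray $\arg s=-\pi/4$. Then $\sqrt{s^2\sigma_j^2+c}=s\sigma_j+o(1)$ uniformly in $j\ge1$. Hence
\[
e^{\ii\pi s\sigma_*}W(s)\ \longrightarrow\ e^{-\ii\pi\sqrt c}\sum_{\mathcal J\ \mathrm{minimizing}}\bigl(\det[v_j]_{j\in\mathcal J}\bigr)^2\ne0 .
\]

By the boundary uniqueness theorem of F. and M. Riesz, the zeros of $W$ on $\mathcal I$ form a relatively closed set of measure zero. There are only countably many distinct determinants $W_Y(\mu)$, so the theorem is proved.
\end{proof}

\subsection{Examples}

\begin{ex}
Let there be two cone points and only one geodesic joining cone points, of length $\ell$. Under (A4), the resonances lie near the curves
\[
\im\la=-\frac{m+(n-1)/2}{\ell}\,\ln\re\la,\qquad m\in\NN_0 ,
\]
at a bounded distance from them. The density of resonances along the curve with the index $m$ is $\frac\ell\pi\binom{m+n-2}{n-2}$. The curve with $m=0$ is the one found in \cite{HW20}, and its density agrees with the spacing $\pi/\ell$ obtained there.
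\end{ex}

\begin{ex}
Regard two points of a smooth nontrapping manifold as cone points. Their links are unit spheres. The kernels $\Dd_Y$ are then supported on pairs of antipodal points, so (A4) fails whenever there is an edge. In this case $\Sigma_M(H)$ is finite for all $M$. Thus a nondegeneracy condition is necessary for Theorem \ref{t:main}(ii), and the set $\Mf$ in Theorem \ref{t:prod} can be empty.
\end{ex}

\section{Discussion on other classes of singularities}

For $n=3$, the weight of a mode with $\al=0$ is $e^{\ii\la\ell_e}\la^{-1}$. This is also the weight of a passage between two point interactions. In both problems the first slope is the reciprocal of the longest distance traveled between two scatterers.

The two problems differ below the first curve. A point interaction has rank one, so in \cite{AK19} the passages compete for the centers, and the diagram is finite. A generic cone point can serve any number of modes on all of its edges at once. As a result, the diagram is infinite and has an explicit form. The density in Theorem \ref{t:main}(iii) grows like
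\[
\frac{M^{n-1}}{2\pi\,(n-1)!}\sum_{e\in\E}\ell_e^{\,n}\qquad\text{as }M\to\infty .
\]

We do not prove the decomposition into chains for metrics that are not of product type and also violate (A4). Proposition \ref{p:exp} holds for them, but the diagram then depends on lower order terms of the diffracted wave, which (F4) does not describe. The cases of collinear or conjugate cone points are also not covered. There the form of the factors $D$ and $G$ changes, and other exponents are to be expected.

\end{document}
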